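\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cond}[theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathsf E}
\newcommand{\T}{\mathsf T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\mathrm e}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\zv}{z^{\mathrm{vx}}}
\newcommand{\ze}{z^{\mathrm e}}
\newcommand{\logit}{\operatorname{logit}}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{The pressure of random cluster models is local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
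We prove that the pressure per particle of the random cluster model converges along every uniformly sparse, locally convergent graph sequence. This holds at all temperatures, for all $q>0$ when the external field $B$ is non-negative, and for all real $B$ when $q\ge2$. The limit depends only on the local limit, which need not be a tree. In the remaining region $1<q<2$, $B<0$, convergence can fail. We also prove convergence for all ferromagnetic two-spin models, which settles a conjecture of Can and van der Hofstad on Ising models with fields of mixed sign.

When the local limit is a tree, we show that the pressure is given by the Bethe formula for all $q>0$ and $B\geq0$. In particular, the replica symmetric formula holds for the ferromagnetic Potts model on Erd\H os--R\'enyi graphs and configuration models at every temperature.
\end{abstract}
\maketitle

\section{Random cluster models}
This section gives the background, the definitions and the results.

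\subsection{Introduction and motivation}
On a lattice, the pressure per particle exists because boxes have negligible boundary. Sparse random graphs are expanders, so this argument is not available. The interpolation method, which replaces it for antiferromagnets, does not apply to ferromagnets; see the discussion in \cite{DMS}. The question is whether the pressure of a ferromagnet is nevertheless determined by the local limit of the graphs.

For the Ising model with constant field on locally tree-like graphs, the answer is yes \cite{DM,DGH,DMS}. Dembo, Montanari and Sun \cite{DMS} formulated the Bethe prediction on general trees, and proved it for Potts models in uniqueness regimes. At all temperatures, results for $q>2$ have been confined to regular graphs. There, Dembo, Montanari, Sly and Sun \cite{DMSS} treated integer $q$ and even degree, Helmuth, Jenssen and Perkins \cite{HJP} large $q$, and Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} all $q\ge2$ with $B=0$. For general local limits, convergence is known in regimes with weak interactions or zero-free regions \cite{BCKL,CF,BBC}.

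The closest work is that of Can and van der Hofstad \cite{CH}. For $q\ge 2$ and $B\ge0$, they extend the rank-2 approximation of \cite{BBC}, and so reduce the model on locally tree-like graphs to an Ising model with degree-dependent fields. They obtain the pressure when these fields have one sign, which covers regular graphs, high fields and low temperatures. The general case is their Conjecture 1.18. We prove this conjecture and identify the limit. For the existence of the limit, we also remove the assumptions that $q\ge2$ and that the graphs are locally tree-like.

\subsection{Model}
Graphs are simple unless stated otherwise. We write $|G|=|V(G)|$, and $\partial v$ and $d_v$ for the neighbours and the degree of $v$.

\para{The random cluster model with external field.} For $A\subseteq E(G)$, let $\mathscr C(A)$ be the set of components, or clusters, of $(V(G),A)$. For $q>0$, $w\ge0$ and $B\in\R$, put
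\begin{equation}\label{Z}
Z_G(q,w,B)=\sum_{A\subseteq E(G)}w^{|A|}\prod_{C\in\mathscr C(A)}\big(1+(q-1)\e^{-B|C|}\big).
\end{equation}
The cluster weights are positive for all cluster sizes exactly when $B\ge0$ or $q\ge1$. For integer $q$, $\e^{B|G|}Z_G(q,w,B)$ is the partition function of the Potts model with inverse temperature $\log(1+w)$ and field $B$ on one colour.

\para{Spin systems.} For a finite spin set, a symmetric $\psi>0$ and $\bar\psi>0$, put
\[
Z_G(\psi,\bar\psi)=\sum_{\sigma}\prod_{v\in V(G)}\bar\psi(\sigma_v)\prod_{uv\in E(G)}\psi(\sigma_u,\sigma_v).
\]
A two-spin model, with spins $\pm$, is \emph{ferromagnetic} when $\psi(+,+)\psi(-,-)\ge\psi(+,-)^2$. The extended Ising model of \cite{CH} has coupling $\beta\ge0$ and field $kd_v+h$ at $v$. It is the case $\psi(\sigma,\sigma')=\e^{\beta\sigma\sigma'+k(\sigma+\sigma')}$, $\bar\psi(\sigma)=\e^{h\sigma}$.

\para{Local convergence.} We refer to \cite{AL,Hof} for local convergence and unimodularity. Our only standing assumption is the following.

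\begin{cond}[Uniformly sparse, locally convergent graphs]\label{cond}
The possibly random graphs $G_n$ converge locally in probability to a random rooted graph with deterministic law $\PP$ and root $o$. The expected average degree of $G_n$ converges to $\EE[d_o]<\infty$.
\end{cond}

We call $(G_n)$ \emph{locally tree-like} if, in addition, the limit is almost surely a tree $\T$.

\para{Organisation.} Section \ref{s-gen} states the results for general graphs, Section \ref{s-tree} those for trees, and Section \ref{s-disc} discusses them. Section \ref{s-loc} proves a general locality theorem. Sections \ref{s-ex}--\ref{s-counter} contain the remaining proofs.

\subsection{Main results for general graphs}\label{s-gen}

\begin{theorem}[Thermodynamic limit of the random cluster model]\label{t-rc}
Let $w\ge0$. Suppose that $q>0$ and $B\ge0$, or that $q\ge2$ and $B\in\R$. Under Condition \ref{cond},
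\[
\frac1{|G_n|}\log Z_{G_n}(q,w,B)\longrightarrow\varphi_\PP(q,w,B)\quad\text{in probability},
\]
where the limit depends on the graphs only through $\PP$.
\end{theorem}

\begin{theorem}[Thermodynamic limit of ferromagnetic two-spin models]\label{t-two}
Under Condition \ref{cond}, for every ferromagnetic two-spin model, $|G_n|^{-1}\log Z_{G_n}(\psi,\bar\psi)$ converges in probability to a constant $\varphi_\PP(\psi,\bar\psi)$ that depends on the graphs only through $\PP$.
\end{theorem}

Theorem \ref{t-two} contains \cite[Conjecture 1.18]{CH}. The case $q=1$ of \eqref{Z} is trivial, so the only admissible parameters that Theorem \ref{t-rc} omits are $1<q<2$ with $B<0$. They cannot be added:

\begin{proposition}[Failure of convergence]\label{p-counter}
For every $B<0$ there are $q\in(1,2)$, $w>0$ and a locally tree-like sequence of bounded degree along which $|G_n|^{-1}\log Z_{G_n}(q,w,B)$ does not converge.
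\end{proposition}

Let $T_G$ denote the Tutte polynomial. Lyons \cite{Lyons} proved that the growth rate of $T_G(1,1)$, the number of spanning trees, is local. We obtain the whole quadrant.

\begin{corollary}[Tutte polynomial]\label{c-tutte}
Under Condition \ref{cond}, $|G_n|^{-1}\log T_{G_n}(x,y)$ converges in probability for all $x,y\ge1$, and the limit is determined by $\PP$. In particular, this holds for the number $T_{G_n}(2,1)$ of spanning forests.
\end{corollary}

\subsection{The Bethe formula on locally tree-like graphs}\label{s-tree}
The Bethe partition function of a spin system is defined by
\[
\log Z_{\rm B}(G)=\max_\mu\Big\{\sum_v\big(\langle\mu_v,\log\bar\psi\rangle+H(\mu_v)\big)+\sum_{uv}\big(\langle\mu_{uv},\log\psi\rangle-I(\mu_{uv})\big)\Big\}.
\]
Here $\mu_{uv}$ is a coupling of the spin laws $\mu_u$ and $\mu_v$, $H$ is entropy and $I$ is mutual information. For ferromagnetic two-spin models, $Z_G\ge Z_{\rm B}(G)$ by Ruozzi's theorem \cite{Ruo}; see also \cite[Corollary 1.10]{CH}. This bound is asymptotically sharp:

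\begin{proposition}[Exactness of the Bethe approximation]\label{p-bethe}
Consider a ferromagnetic two-spin model, or a ferromagnetic Potts model with any field $B\in\R$. On locally tree-like graphs, $|G_n|^{-1}\log\big(Z_{G_n}/Z_{\rm B}(G_n)\big)\to0$ in probability.
\end{proposition}

\para{Two-spin models.} For $y\in\R$, let $\nu_y$ be the law on $\{+,-\}$ with $\nu_y(+)/\nu_y(-)=\e^y$. Put $\hat\nu_y(\sigma)=\sum_{\sigma'}\psi(\sigma,\sigma')\nu_y(\sigma')$ and
\begin{gather*}
\gamma(y)=\log\frac{\hat\nu_y(+)}{\hat\nu_y(-)},\qquad \ell=\log\frac{\bar\psi(+)}{\bar\psi(-)},\\
\zv(y_1,\dots,y_d)=\sum_\sigma\bar\psi(\sigma)\prod_{j=1}^d\hat\nu_{y_j}(\sigma),\qquad \ze(y,y')=\sum_\sigma\nu_y(\sigma)\hat\nu_{y'}(\sigma).
\end{gather*}
The belief propagation equations and the Bethe functional are
\begin{gather}
y_{u\to v}=\ell+\sum_{j\in\partial u\setminus\{v\}}\gamma(y_{j\to u}),\label{BP}\\
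\Phi(y)=\EE\Big[\log\zv\big((y_{j\to o})_{j\in\partial o}\big)-\frac12\sum_{j\in\partial o}\log\ze(y_{j\to o},y_{o\to j})\Big].\label{Phi}
\end{gather}
As in \cite{DMS}, a solution is \emph{measurable} when $y_{u\to v}$ is a measurable function of $(\T,u,v)$ and \eqref{BP} holds almost surely.

In the unimodular Galton--Watson tree ${\rm UGW}(D)$, with $0<\E[D]<\infty$, the root has $D$ children and every other vertex has $D^*$ children, where $\mathbb P(D^*=k)=(k+1)\mathbb P(D=k+1)/\E[D]$. For a law $\pi$ on $\R$, let $Y_1,Y_2,\dots$ be i.i.d.\ with law $\pi$, independent of $D$ and $D^*$. The distributional versions of \eqref{BP} and \eqref{Phi} are
\begin{equation}\label{RDE}
Y_1\overset{d}{=}\ell+\sum_{i=1}^{D^*}\gamma(Y_i),\qquad
\Phi(\pi)=\E\log\zv(Y_1,\dots,Y_D)-\frac{\E[D]}2\,\E\log\ze(Y_1,Y_2).
\end{equation}

\begin{theorem}[Bethe formula for two-spin models]\label{t-bethe2}
For a ferromagnetic two-spin model on locally tree-like graphs:
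\begin{enumerate}
\item[(a)] $\varphi_\PP(\psi,\bar\psi)=\max_y\Phi(y)$, where $y$ ranges over the measurable solutions of \eqref{BP};
\item[(b)] if $\PP={\rm UGW}(D)$, then $\varphi_\PP(\psi,\bar\psi)=\max_\pi\Phi(\pi)$, where $\pi$ ranges over the solutions of the fixed-point equation in \eqref{RDE}.
\end{enumerate}
\end{theorem}

\para{Random cluster models.} Put $P(h)=\e^h/(\e^h+q-1)$ and $Q(h)=1/(\e^h+q-1)$. For this model, we use \eqref{BP}--\eqref{RDE} with messages called $h$, with $(\ell,\gamma)$ replaced by $(B,g)$, and with
\begin{equation}\label{rcfun}
\begin{gathered}
g(h)=\log\frac{1+wP(h)}{1+wQ(h)},\qquad \ze(h,h')=1+w\big(P(h)P(h')+(q-1)Q(h)Q(h')\big),\\
\zv(h_1,\dots,h_d)=\prod_{j}(1+wP(h_j))+(q-1)\e^{-B}\prod_j(1+wQ(h_j)).
\end{gathered}
\end{equation}

\begin{theorem}[Bethe formula for the random cluster model]\label{t-betherc}
Let $w>0$ and $B\ge0$, and let $(G_n)$ be locally tree-like.
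\begin{enumerate}
\item[(a)] If $q\ge2$, then $\varphi_\PP(q,w,B)=\max_h\Phi(h)$ over the measurable real solutions of \eqref{BP}. If $\PP={\rm UGW}(D)$, this equals $\max_\pi\Phi(\pi)$ over the solutions of \eqref{RDE}.
\item[(b)] If $0<q\le2$, then \eqref{BP} has a largest non-negative solution $h$, and $\varphi_\PP(q,w,B)=\Phi(h)$. For $B>0$, there is no other non-negative solution.
\end{enumerate}
\end{theorem}

This covers the configuration model with any degree law of finite mean. It also covers the Erd\H os--R\'enyi graph with edge probability $c/n$, where $D$ and $D^*$ are both Poisson with mean $c$.

\subsection{Discussion and open problems}\label{s-disc}
\mbox{}

\para{Method and relation to the literature.} For $q\ge1$ we use no uniqueness or decay of correlations, and these do fail at first-order transitions. We write $\log Z_G$ as the value of a control problem, a discrete analogue of the Bou\'e--Dupuis formula \cite{BD}. This problem is supermodular, so its Lov\'asz extension \cite{Lov,Bach} is concave. A bounded number of gradient steps nearly maximises it, and each step is local. A zero-temperature relative is Cs\'oka's local approximation of maximum flow \cite{Cso}. Liu and Yin \cite{LY} recently gave subexponential-time algorithms for log-supermodular partition functions; we have not compared their method with ours.

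For $q<1$, we combine the log-concavity theorem of Br\"and\'en and Huh \cite{BH} with entropic independence \cite{AJKPV}. The proof of Theorem \ref{t-betherc}(b) follows the concavity and interpolation scheme of \cite{DM,DMS}, where $q=2$ is treated. For uniqueness on wired trees, see \cite{Hag,BGPZ}. For regular graphs of large girth, \cite[Theorem 1.2]{BBC} lists the points where the Tutte polynomial was known to converge. Corollary \ref{c-tutte} fills the gap $0<(x-1)(y-1)<2$ in that list.

\para{Open problems.} For $q>2$ we do not determine which solution maximises $\Phi$, so the order of the phase transition for general degree laws remains open. We give no formula for the limit when $B<0$ and $q>2$ is not an integer. Finally, Proposition \ref{p-counter} does not say for which $q\in(1,2)$ convergence can fail.

\section{Locality for supermodular and log-concave weights}\label{s-loc}
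In this section, all graphs have maximal degree at most a fixed $\Delta\geq1$. Let $\mathcal N_r(v)$ be the rooted ball of radius $r$ around $v$. A graph parameter $X_G$ is \emph{estimable} if, for every $\varepsilon>0$, there are $r$ and a function $F$ of rooted balls such that
\[
\Big|X_G-\sum_{v}F(\mathcal N_r(v))\Big|\le\varepsilon|G|\qquad\text{for all }G.
\]
A parameter that can be approximated within $\varepsilon|G|$ by an estimable one, for every $\varepsilon$, is itself estimable.

The set of \emph{sites} $I$ is either $V(G)$ or $E(G)$, and $N=|I|\le\Delta|G|$. A quantity attached to a site is \emph{$r$-local} if it is a fixed function of the isomorphism class of the $r$-ball around the site, including any labels on that ball. A sum over sites of local quantities of the unlabelled graph is estimable.

A \emph{weight} assigns to each $G$ a function $f\colon2^I\to\R$ with $f(\emptyset)=0$. Put
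\[
Z(f)=\sum_{A\subseteq I}\e^{f(A)},\qquad \mu(A)=\e^{f(A)}/Z(f),\qquad \partial_if(A)=f(A\cup\{i\})-f(A\setminus\{i\}).
\]
The weight is \emph{quasi-local} if $|\partial_if|\le L$ for a constant $L$, and for every $\delta>0$ there are $r$ and $r$-local functions $\tilde\partial_if(A)\in[-L,L]$ with $|\tilde\partial_if-\partial_if|\le\delta$. Here $A$ is viewed as a labelling of the sites.

\begin{theorem}[Locality of the pressure]\label{t-loc}
For a quasi-local weight $f$, the parameter $\log Z(f)$ is estimable in each of the following cases:
\begin{enumerate}
\item[(a)] $f$ is supermodular, that is, each $\partial_if(A)$ is non-decreasing in $A$;
\item[(b)] $\sum_A\e^{f(A)}\prod_{i\in A}z_i$ is a log-concave function of $z\in(0,\infty)^I$.
\end{enumerate}
\end{theorem}

\subsection{Supermodular weights: Proof of Theorem \ref{t-loc}(a)}
Give the sites independent labels $T_i,U_i$, uniform on $(0,1)$. Let $\cF_i$ be generated by $T=(T_j)_{j\in I}$ and by those $U_j$ with $T_j<T_i$. A \emph{strategy} is a family $p=(p_i)$ of $\cF_i$-measurable variables in $[0,1]$. With $s$ the binary entropy function, put
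\[
X(p)=\{i\colon U_i\le p_i\},\qquad J(p)=\E\Big[f(X(p))+\sum_is(p_i)\Big].
\]
For an integer $K\ge2$, let $J_K$ be the supremum of $J$ over strategies with values in $\{0,1/K,\dots,1\}$.

\begin{lemma}[Control representation]\label{l-control}
$\log Z(f)-N\big(L/K+s(1/K)\big)\le J_K\le\log Z(f)$.
\end{lemma}
\begin{proof}
Condition on $T$ and reveal the sites in the order given by $T$. The states of the sites before $i$ are $\cF_i$-measurable, and given $\cF_i$, site $i$ belongs to $X(p)$ with probability $p_i$. Conditioning reduces entropy, so the chain rule gives $H(X(p)\mid T)\ge\sum_i\E s(p_i)$. The Gibbs variational principle now yields $J(p)\le\log Z(f)$.

Next let $p_i$ be the conditional probability under $\mu$ that $i$ is present, given the states of the earlier sites. Then $X(p)$ has law $\mu$ and $J(p)=\log Z(f)$. Round each of these random variables $p_i$ down to a multiple of $1/K$. This changes the state of $i$ with probability at most $1/K$, and changes $s(p_i)$ by at most $s(1/K)$.
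\end{proof}

\para{A concave relaxation.} Let $\Sigma=\{x\in[0,1]^K\colon x_1\ge\dots\ge x_K\}$. Let $\mathcal X$ be the set of families $x=(x_i)_{i\in I}$ in which $x_i$ is $\cF_i$-measurable with values in $\Sigma$. We use the inner product $\langle x,x'\rangle=\E\sum_{i,l}x_{i,l}x'_{i,l}$. For $x\in\mathcal X$ and $t\in(0,1)$, define a strategy by $p_i^t=\#\{l\colon x_{i,l}>t\}/K$, and put
\[
\hat J(x)=\int_0^1J(p^t)\,dt.
\]
Every strategy allowed in $J_K$ arises from a $\{0,1\}$-valued $x$. Hence $\sup_{\mathcal X}\hat J=J_K$.

Put $\xi_i=\lceil KU_i\rceil$, $\zeta_i=x_{i,\xi_i}$ and $c_l=s(l/K)-s((l-1)/K)$. Then $X(p^t)=\{i\colon\zeta_i>t\}$, so
\begin{equation}\label{Jhat}
\hat J(x)=\E\Big[\int_0^1f(\{i\colon\zeta_i>t\})\,dt+\sum_{i,l}c_lx_{i,l}\Big].
\end{equation}
Order the sites by decreasing $\zeta$, breaking ties by $T$, and let $S_i(x)$ be the set of sites that precede $i$. By supermodularity, for every $A\subseteq I$,
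\[
f(A)=\sum_{i\in A}\partial_if(S_i(x)\cap A)\le\sum_{i\in A}\partial_if(S_i(x)),
\]
with equality when $A=\{i\colon\zeta_i>t\}$. Define
\[
\Gamma_{i,l}(x)=c_l+\E\big[\partial_if(S_i(x))\mathbf 1_{\{\xi_i=l\}}\mid\cF_i\big].
\]
Apply the inequality to the level sets that appear in \eqref{Jhat} for another $x'\in\mathcal X$. Since $x'_i$ is $\cF_i$-measurable, we obtain
\begin{equation}\label{supergrad}
\hat J(x')\le\langle\Gamma(x),x'\rangle\quad\text{for all }x'\in\mathcal X,\qquad \hat J(x)=\langle\Gamma(x),x\rangle.
\end{equation}

\para{Gradient ascent.} Define $\tilde\Gamma$ like $\Gamma$, with $\tilde\partial_if$ in place of $\partial_if$. For $x,x'\in\mathcal X$,
\begin{equation}\label{inexact}
|\langle\Gamma(x)-\tilde\Gamma(x),x'\rangle|\le\delta N,\qquad \|\tilde\Gamma(x)\|^2\le NK(L+1)^2,\qquad\|x\|^2\le NK.
\end{equation}
Fix an integer $M$, put $\eta=((L+1)\sqrt M)^{-1}$, and let $\Pi$ be the Euclidean projection onto $\Sigma$. Set $x^0=0$ and
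\[
x_i^{m+1}=\Pi\big(x_i^m+\eta\tilde\Gamma_i(x^m)\big).
\]
Then $x^m\in\mathcal X$. Since $\Pi$ is $1$-Lipschitz, every $x\in\mathcal X$ satisfies
\[
\|x^{m+1}-x\|^2\le\|x^m-x\|^2-2\eta\langle\tilde\Gamma(x^m),x-x^m\rangle+\eta^2NK(L+1)^2.
\]
Summing over $m<M$ gives
\[
\frac1M\sum_{m<M}\langle\tilde\Gamma(x^m),x-x^m\rangle\le \frac{NK(L+1)}{\sqrt M}.
\]
By \eqref{supergrad} and \eqref{inexact}, the number $W=M^{-1}\sum_{m<M}\langle\tilde\Gamma(x^m),x^m\rangle$ therefore satisfies
\begin{equation}\label{W}
J_K-\delta N-NK(L+1)/\sqrt M\le W\le J_K+\delta N.
\end{equation}

\para{Locality.} Suppose that all $x^m_j$ are $R$-local in the graph labelled by $(T,U)$. Whether $j\in S_i(x^m)$ depends only on $(\zeta_i,T_i)$ and $(\zeta_j,T_j)$. Hence $\tilde\partial_if(S_i(x^m))$ is $(R+r+1)$-local. Conditioning on $\cF_i$ integrates out the independent labels $U_j$ with $T_j\ge T_i$, which preserves locality. So $\tilde\Gamma_i(x^m)$ and $x_i^{m+1}$ are $(R+r+1)$-local.

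By induction, and after taking expectations, $W$ is a sum over sites of $M(r+1)$-local quantities of the unlabelled graph. Choose $K$ large, then $\delta$ small and $M$ large. Lemma \ref{l-control} and \eqref{W} complete the proof.\qed

\subsection{Log-concave weights: Proof of Theorem \ref{t-loc}(b)}
Let $\Psi(a,b)=a\log(a/b)-a+b\ge0$. For a law $\nu$ on $2^I$ with full support, write $\nu[i]=\nu(\{A\colon i\in A\})$, and $\rho^\nu_i(A)=\nu(A\cup\{i\})/\nu(A)$ for $i\notin A$. The first inequality below is entropic independence \cite{AJKPV}. The second is an analogue of Wu's inequality \cite{Wu}, and follows from the first by the localisation argument of \cite{CE}. We include both proofs.

\begin{lemma}[Entropy inequalities]\label{l-ent}
In case {\rm(b)}, for every $\nu$ with full support,
\begin{equation}\label{ent}
\sum_i\Psi(\nu[i],\mu[i])\le\KL(\nu\|\mu)\le\sum_A\sum_{i\notin A}\nu(A)\Psi\big(\rho_i^\nu(A),\rho_i^\mu(A)\big).
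\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal G(z)=\sum_A\mu(A)\prod_{i\in A}z_i$. Concavity gives $\log\mathcal G(z)\le\sum_i\mu[i](z_i-1)$. The variational principle gives $\KL(\nu\|\mu)\ge\sum_i\nu[i]\log z_i-\log\mathcal G(z)$. Taking $z_i=\nu[i]/\mu[i]$ proves the first inequality.

Let $A_t$ be obtained from $A$ by keeping each element independently with probability $t\in(0,1]$. Let $\nu^t,\mu^t$ be the laws of $A_t$, and put $k(t)=\KL(\nu^t\|\mu^t)$, so that $k(0+)=0$. We have
\[
t\,\frac{d}{dt}\nu^t(S)=|S|\nu^t(S)-\sum_{i\notin S}\nu^t(S\cup\{i\}),
\]
and the same for $\mu^t$. Differentiating $k$ then gives
\begin{equation}\label{kprime}
k'(t)=\frac1t\sum_S\sum_{i\notin S}\nu^t(S)\Psi\big(\rho_i^{\nu^t}(S),\rho_i^{\mu^t}(S)\big).
\end{equation}
For $t<1$, let $\nu_S,\mu_S$ be the laws of $A\setminus S$ given $A_t=S$. Then $\rho_i^{\nu^t}(S)=\frac t{1-t}\nu_S[i]$, and likewise for $\mu$.

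The generating polynomial of $\mu_S$ is proportional to $(\prod_{i\in S}\partial_{z_i}\mathcal G)((1-t)z)$. It is log-concave, because $\partial_{z_i}\mathcal G=\lim_{z_i\to\infty}\mathcal G/z_i$. So the first inequality applies to $\mu_S$. As $\Psi$ is homogeneous of degree one, the chain rule for relative entropy gives
\[
(1-t)k'(t)\le\sum_S\nu^t(S)\KL(\nu_S\|\mu_S)=k(1)-k(t).
\]
Thus $(k(1)-k(t))/(1-t)$ is non-decreasing in $t$, and $k(1)\le k'(1)$. By \eqref{kprime}, this is the second inequality.
\end{proof}

\para{A local dynamics.} Consider the Markov chain on $2^I$ in which a present site is removed at rate $1$, and an absent site $i$ is added at rate $\tilde b=\exp(\tilde\partial_if(A))$. Start it from the uniform law, and let $\nu_t$ be its law at time $t$. Abbreviate $b=\rho_i^\mu(A)=\exp(\partial_if(A))$ and $\rho=\rho_i^{\nu_t}(A)$. Then
\[
\frac d{dt}\KL(\nu_t\|\mu)=\sum_A\sum_{i\notin A}\nu_t(A)(\tilde b-\rho)\log\frac\rho b .
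\]
We have $(\tilde b-\rho)\log(\rho/b)=\Psi(\tilde b,b)-\Psi(\rho,b)-\Psi(\tilde b,\rho)$ and $\Psi(\tilde b,b)\le\e^L\delta^2$. By \eqref{ent}, the derivative is at most $N\e^L\delta^2-\KL(\nu_t\|\mu)$. Also $\KL(\nu_0\|\mu)\le2LN$. Since $\Psi(a,b)\ge(a-b)^2/2$ on $(0,1]^2$, we conclude that
\begin{equation}\label{marg}
\sum_i(\nu_t[i]-\mu[i])^2\le2\KL(\nu_t\|\mu)\le2N\big(2L\e^{-t}+\e^L\delta^2\big).
\end{equation}

Construct the chain from independent Poisson clocks of rate $1+\e^L$ at the sites, each ring carrying a uniform variable. The state of $i$ at time $t$ is determined inside the ball of radius $j(r+1)$, unless there are $j$ successive rings leading to $i$, each at a site in the $r$-ball of the next. This has probability at most $(Ct)^j/j!$, where $C=C(\Delta,r,L)$. So $\nu_t[i]$ is uniformly approximated by local quantities. By \eqref{marg} and Cauchy--Schwarz, $\E_\mu|A|=\sum_i\mu[i]$ is estimable.

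This applies to each weight $f_\lambda(A)=f(A)-\lambda|A|$, with Gibbs measure $\mu_\lambda$. Now
\[
\log Z(f)=\log Z(f_\Lambda)+\int_0^\Lambda\E_{\mu_\lambda}|A|\,d\lambda,\qquad0\le\log Z(f_\Lambda)\le N\e^{L-\Lambda}.
\]
The integrand is monotone with values in $[0,N]$, so a Riemann sum of mesh $\varepsilon$ is within $\varepsilon N$ of the integral. Hence $\log Z(f)$ is estimable.\qed

\section{Existence of the pressure: Proofs of Theorems \ref{t-rc} and \ref{t-two}}\label{s-ex}

\subsection{Bounded degrees}
We first show that, for each $\Delta$, the log-partition functions in both theorems are estimable.

\para{Two-spin models.} Take $I=V(G)$. Let $f(A)$ be the log-weight of the configuration with plus set $A$, minus that of the all-minus configuration. The increments of $f$ are bounded and $1$-local. They are non-decreasing because the model is ferromagnetic. The subtracted term is linear in $|G|$ and $|E(G)|$. So Theorem \ref{t-loc}(a) applies.

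\para{Random cluster models.} We may assume $w>0$. Take $I=E(G)$. For a positive sequence $\theta$ with $\theta(m)\to1$, let
\[
f(A)=|A|\log w+\sum_{C\in\mathscr C(A)}\log\theta(|C|)-|G|\log\theta(1).
\]
If the ends of $e$ are connected in $A\setminus\{e\}$, then $\partial_ef(A)=\log w$. Otherwise, if their clusters have sizes $a$ and $b$,
\begin{equation}\label{incr}
\partial_ef(A)=\log w+\log\frac{\theta(a+b)}{\theta(a)\theta(b)}.
\end{equation}
Explore each of the two clusters until it is exhausted or exceeds size $R$. If both exceed $R$, then $\partial_ef(A)$ is close to $\log w$, whether or not they coincide. If only one does, and the other has size $a$, then $\partial_ef(A)$ is close to $\log(w/\theta(a))$. If neither does, then $\partial_ef(A)$ is known exactly. The errors vanish uniformly as $R\to\infty$, so $f$ is quasi-local. There are four cases.

\emph{Case $q\ge1$, $B>0$.} Take $\theta(m)=1+(q-1)\e^{-Bm}$. This sequence is log-convex, non-increasing and at least $1$. So the ratio in \eqref{incr} is non-decreasing in $a$ and in $b$, and is at most $1$. Hence $f$ is supermodular, as in \cite{BBCK}, and Theorem \ref{t-loc}(a) applies.

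\emph{Case $q\ge2$, $B<0$.} After extracting the factor $\e^{-B|G|}$, the cluster weight is $q-1+\e^{Bm}$. Replace it by $\theta(m)=1+(q-2)\e^{-\eta m}+\e^{Bm}$, with $\eta>0$. This multiplies it by a factor in $[\e^{-\eta m},1]$, and so changes $\log Z_G$ by at most $\eta|G|$. The new $\theta$ has the three properties used in the previous case, and $\eta$ is arbitrary.

\emph{Case $q<1$, $B>0$.} Again take $\theta(m)=1+(q-1)\e^{-Bm}$. By \cite[Theorems 2.30 and 4.10]{BH}, for any graph and $0<q\le1$, the polynomial $\sum_Aq^{|\mathscr C(A)|}\prod_{e\in A}w_e$ is log-concave on the positive orthant. Apply this to $G$ with one extra vertex joined to all others, and fix the weights of the new edges at $\e^B-1$. Summing over the new edges gives
\[
q\e^{B|G|}\sum_{A\subseteq E(G)}\prod_{e\in A}w_e\prod_{C\in\mathscr C(A)}\theta(|C|).
\]
So Theorem \ref{t-loc}(b) applies.

\emph{Case $B=0$.} For $B\ge0$ we have $|\partial_B\log Z_G(q,w,B)|\le|G|\,|q-1|/\min(q,1)$. Let $B\downarrow0$.

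\subsection{General degrees}\label{s-trunc}
Under Condition \ref{cond}, the average degree is at least $\EE[d_o]-o(1)$ with high probability, and its mean tends to $\EE[d_o]$. It therefore converges in probability. By passing to almost surely convergent subsequences, we may assume here and in all later proofs that the given sequence $(G_n)$ is deterministic.

Let $G^\Delta$ be obtained from $G$ by deleting all edges that meet a vertex of degree greater than $\Delta$. Deleting one edge changes $\log Z_G$ by at most a constant $C$ that depends only on the model. For the random cluster model, this holds because the ratio in \eqref{incr} is bounded. Thus
\begin{equation}\label{trunc}
\limsup_{n\to\infty}\frac{1}{|G_n|}\big|\log Z_{G_n}-\log Z_{G_n^\Delta}\big|\le C\,\EE\big[d_o\mathbf 1_{\{d_o>\Delta\}}\big].
\end{equation}
The graphs $G_n^\Delta$ converge locally to a law $\PP^\Delta$ determined by $\PP$. By estimability, their pressure converges to a number $\varphi_{\PP^\Delta}$ determined by $\PP^\Delta$. By \eqref{trunc}, the pressure of $G_n$ converges to $\varphi_\PP=\lim_{\Delta\to\infty}\varphi_{\PP^\Delta}$. This proves both theorems.\qed

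\begin{proof}[Proof of Corollary \ref{c-tutte}]
Let $c(G)$ be the number of components of $G$. For $x,y>1$,
\[
T_G(x,y)=(x-1)^{-c(G)}(y-1)^{-|G|}Z_G\big((x-1)(y-1),y-1,0\big).
\]
The ratio $c(G_n)/|G_n|$ converges, since it is the average over vertices of the inverse component size. This proves the claim for $x,y>1$. The polynomial $T_G$ has non-negative coefficients and total degree at most $|E(G)|$. So, for $x,y\ge1$,
\[
T_G(x,y)\le T_G(x+\varepsilon,y+\varepsilon)\le(1+\varepsilon)^{|E(G)|}T_G(x,y),
\]
which extends the claim to the boundary.
\end{proof}

\section{The Bethe formula for two-spin models}\label{s-bethe}

\subsection{Lifts: Proof of Proposition \ref{p-bethe}}
A $k$-lift of $G$ replaces each vertex by $k$ copies, and each edge by a perfect matching between the copies of its ends. Vontobel's theorem \cite{Von} states that $\limsup_{k\to\infty}(\E Z_{\tilde G})^{1/k}=Z_{\rm B}(G)$, where $\tilde G$ is a uniformly random $k$-lift of $G$.

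If $\mathcal N_r(v)$ is a tree, then every copy of $v$ in a lift has the same $r$-ball. So any sequence of lifts $\tilde G_n$ of the graphs $G_n$ satisfies Condition \ref{cond} with the same $\PP$. By Theorems \ref{t-rc} and \ref{t-two}, its pressure has the same limit $\varphi$. As the lifts were arbitrary,
\[
\sup_{\tilde G\text{ a lift of }G_n}\Big|\frac1{|\tilde G|}\log Z_{\tilde G}-\varphi\Big|\longrightarrow0.
\]
Vontobel's theorem now gives $|G_n|^{-1}\log Z_{\rm B}(G_n)\to\varphi$.\qed

\subsection{General trees: Proof of Theorem \ref{t-bethe2}(a)}\label{s-gentree}
Write $\varphi=\varphi_\PP(\psi,\bar\psi)$, and identify $m\in[0,1]$ with the spin law that gives mass $m$ to $+$. The function $\gamma$ is bounded, and $0\le\gamma'\le1$ because the model is ferromagnetic. We have $\log Z_{\rm B}(G)=\max_m\cB_G(m)$, where
\[
\cB_G(m)=\sum_v\kappa_0(m_v)+\sum_{uv}\kappa(m_u,m_v),\qquad\kappa_0(m)=\langle m,\log\bar\psi\rangle+s(m),
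\]
and $\kappa(m,m')$ is the maximum of $\langle\tau,\log\psi\rangle-I(\tau)$ over couplings $\tau$ of $m$ and $m'$. The function $\kappa$ is symmetric and continuous on $[0,1]^2$.

\para{The edge term.} The laws $\tau_{y,y'}=\psi\cdot(\nu_y\otimes\nu_{y'})/\ze(y,y')$ form an exponential family. Their marginals satisfy
\begin{equation}\label{mm}
\logit m=y+\gamma(y'),\qquad\logit m'=y'+\gamma(y),
\end{equation}
where $\logit m=\log(m/(1-m))$. The map $(y,y')\mapsto(m,m')$ is a diffeomorphism from $\R^2$ onto $(0,1)^2$, and its Jacobian is a positive definite covariance matrix. Among couplings of $m$ and $m'$, the objective equals $-\KL(\tau\|\tau_{y,y'})$ plus a constant. So $\tau_{y,y'}$ is optimal, and substitution gives
\begin{equation}\label{kappa}
\kappa(m,m')=\langle m,\log\hat\nu_{y'}\rangle+\langle m',\log\hat\nu_y\rangle-\log\ze(y,y'),\qquad\partial_1\kappa(m,m')=\gamma(y').
\end{equation}
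For the derivative, note that the first expression is stationary in $y$ and $y'$. It follows that $\partial_2\partial_1\kappa=\gamma'(y')\,\partial y'/\partial m'\ge0$. Thus $\kappa$ is supermodular, as observed in \cite{WJ}.

\para{Critical points.} Given $m\in(0,1)^{V}$, define $(y_{u\to v},y_{v\to u})$ from $(m_u,m_v)$ by \eqref{mm}. By \eqref{kappa}, $\partial\cB_G/\partial m_v=0$ if and only if
\begin{equation}\label{crit}
\logit m_v=\ell+\sum_{j\in\partial v}\gamma(y_{j\to v}).
\end{equation}
By \eqref{mm}, this implies \eqref{BP}. Conversely, a solution of \eqref{BP} defines $m$ through \eqref{crit}, and \eqref{mm} then holds on every edge. Under \eqref{crit},
\begin{equation}\label{kappa0}
\kappa_0(m_v)=\log\zv\big((y_{j\to v})_j\big)-\sum_{j\in\partial v}\langle m_v,\log\hat\nu_{y_{j\to v}}\rangle .
\end{equation}
Since $\partial_1\kappa$ is bounded and $s'$ is infinite at $0$ and $1$, each maximiser of $\cB_G$ is interior. It therefore satisfies
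\begin{equation}\label{apriori}
|\logit m_v|\le|\ell|+d_v\|\gamma\|_\infty.
\end{equation}

\para{Markings of the tree.} A \emph{marking} is a unimodular random marked tree $(\T,o,m)$ with marks in $[0,1]$ and $(\T,o)\sim\PP$. It is \emph{measurable} if $m_v=M(\T,v)$ for a measurable function $M$. Put
\[
\cB(m)=\E\Big[\kappa_0(m_o)+\frac12\sum_{j\in\partial o}\kappa(m_o,m_j)\Big].
\]
If a marking satisfies \eqref{crit}, then \eqref{kappa}, \eqref{kappa0} and unimodularity give $\cB(m)=\Phi(y)$. All the edge terms involved are bounded, so $\EE[d_o]<\infty$ suffices here.

\begin{lemma}[Rearrangement]\label{l-rearr}
Let $m$ be a marking, and let $M^t(\T,o)$ be the $t$-quantile of the conditional law of $m_o$ given $(\T,o)$. Then $\cB(m)\le\int_0^1\cB(M^t)\,dt$. Moreover, $\cB(m)\le\varphi$ for every marking.
\end{lemma}
\begin{proof}
Let $\lambda(\T,o)$ be that conditional law. Consider the finite measure $\E\sum_{j\in\partial o}$ on marked trees rooted at a directed edge $(o,j)$. For any function $\phi$ of $(\T,o,j)$, the sum $\sum_j\phi(\T,o,j)$ is a function of $(\T,o)$. So, under this measure, the conditional law of $m_o$ given $(\T,o,j)$ is $\lambda(\T,o)$. By unimodularity, that of $m_j$ is $\lambda(\T,j)$.

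Among all couplings of two laws on $[0,1]$, the quantile coupling maximises the mean of a continuous supermodular function \cite{Tch}. Applying this to $\kappa$ proves the first claim. The vertex term is unchanged.

It remains to show that $\cB(M)\le\varphi$ for measurable $M$. Let $M_r=\EE[M\mid\mathcal N_r(o)]$, extended arbitrarily to the other finite balls. Using $M_r$ on $G_n$, Proposition \ref{p-bethe} gives
\[
\cB(M_r)=\lim_n|G_n|^{-1}\cB_{G_n}(M_r)\le\varphi.
\]
As $r\to\infty$, $M_r\to M$ almost surely at the root, and hence at every vertex. Dominated convergence finishes the proof.
\end{proof}

The lemma gives $\Phi(y)\le\varphi$ for every measurable solution $y$. To find one that attains equality, mark $G_n$ by a maximiser of $\cB_{G_n}$ and take a subsequential local limit. This is a marking that satisfies \eqref{apriori}, and $\cB(m)=\varphi$ by Proposition \ref{p-bethe}. By the lemma, some quantile $M=M^t$ has $\cB(M)=\varphi$, and it also satisfies \eqref{apriori}.

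Let $\phi(\T,o)$ be bounded and supported on $\{d_o\le\Delta\}$. For small $|\varepsilon|$, $M+\varepsilon\phi$ is a marking, so $\varepsilon\mapsto\cB(M+\varepsilon\phi)$ is maximal at $0$. Differentiating and using unimodularity gives
\[
\EE\Big[\phi(\T,o)\Big(\ell-\logit M(\T,o)+\sum_{j\in\partial o}\gamma(y_{j\to o})\Big)\Big]=0.
\]
As $\phi$ and $\Delta$ are arbitrary, \eqref{crit} holds almost surely. The messages $y$ of $M$ thus form a measurable solution with $\Phi(y)=\varphi$.\qed

\subsection{Galton--Watson trees: Proof of Theorem \ref{t-bethe2}(b)}
Let $\pi$ solve \eqref{RDE}. Place independent messages with law $\pi$ at depth $r$ of $\T$, and run \eqref{BP} towards the root. By \eqref{RDE}, these constructions are consistent in $r$. They thus define all messages directed towards the root, and \eqref{BP} defines the others. Seen from a directed edge, the two halves of the tree with their inward messages are i.i.d., so the resulting marking is unimodular. Lemma \ref{l-rearr} gives $\Phi(\pi)=\cB(m)\le\varphi$.

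We must now find a solution with $\Phi(\pi)\ge\varphi$. Suppose first that $D\le\Delta$. We treat $\ell$ as a parameter by varying $\bar\psi(+)$.

Let $G$ be the configuration model on $n$ vertices, with degrees at most $\Delta$ whose empirical law tends to that of $D$. We keep loops and multiple edges in $\cB_G$. There are $o(n)$ of them with high probability, so $n^{-1}\E\max\cB_G\to\varphi$. By supermodularity, the maximisers of $\cB_G$ form a compact lattice. Let $m^G$ be the largest one. Let $y_a^G$ be the corresponding message sent along the half-edge $a$, and let $\pi_G$ be the empirical law of these messages. They lie in a fixed compact interval.

\para{Switching.} Choose a uniform vertex $o$, with half-edges $a_1,\dots,a_d$, and independent uniform half-edges $c_1,\dots,c_d$. Write $\bar a$ for the partner of $a$ in $G$. With high probability, the half-edges $a_i,\bar a_i,c_i,\bar c_i$ are all distinct. In that case, form $G'$ by re-pairing them as $\{a_i,c_i\}$ and $\{\bar a_i,\bar c_i\}$. Otherwise put $G'=G$. On the event of distinctness, $(G,(c_i))\mapsto(G',(\bar a_i))$ is an involution. So $(G',o)$ has the same law as $(G,o)$.

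\begin{lemma}[Bounded response]\label{l-resp}
$\int_\R\|m^G-m^{G'}\|_1\,d\ell\le8\Delta^2\|\gamma\|_\infty$.
\end{lemma}
\begin{proof}
Let $G^0$ be $G$ without the switched edges, and let $S$ be the set of their ends, so that $|S|\le4\Delta$. Put
\[
\cB^\pm(m)=\cB_{G^0}(m)\pm\Delta\|\gamma\|_\infty\sum_{v\in S}m_v,
\]
with largest maximisers $m^\pm$. By \eqref{kappa}, $\cB^+-\cB_G$ is non-decreasing in $m$. With supermodularity, this gives, as in \cite{Top},
\[
\cB^+(m^G\vee m^+)-\cB^+(m^+)\ge\cB^+(m^G)-\cB^+(m^G\wedge m^+)\ge\cB_G(m^G)-\cB_G(m^G\wedge m^+)\ge0.
\]
Hence $m^G\le m^+$. In the same way $m^-\le m^G$, and both bounds hold for $G'$. The function $\max\cB^\pm$ is convex in $\ell$, with derivative $\sum_vm_v^\pm$ almost everywhere. Finally, $0\le\max\cB^+-\max\cB^-\le2\Delta\|\gamma\|_\infty|S|$. Integrating $\sum_v(m_v^+-m_v^-)$ over $\ell$ proves the lemma.
\end{proof}

\para{Independence of the incoming messages.} By Fatou's lemma, for almost every $\ell$ there is a subsequence along which $\E\|m^G-m^{G'}\|_1$ is bounded. Fix such an $\ell$ and such a subsequence. On the compact set allowed by \eqref{apriori}, the messages of an edge are Lipschitz functions of its two marks. Hence
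\[
\Xi=\sum_{a\text{ not switched}}|y_a^G-y_a^{G'}|
\]
has bounded mean. In particular, the Wasserstein distance between $\pi_G$ and $\pi_{G'}$ tends to $0$ in probability.

Fix $R$, and iterate \eqref{BP} $R$ times, starting from $y_{c_i}$. With high probability, all edges met in these iterations are distinct and not switched. Since $\gamma$ is $1$-Lipschitz, $|y^G_{c_i}-y^{G'}_{c_i}|$ is at most the contribution to $\Xi$ of any one of the $R$ levels. It is therefore at most $\Xi/R$. As $R$ is arbitrary, $y^G_{c_i}-y^{G'}_{c_i}\to0$ in probability.

The messages that $o$ receives in $G'$ are the $y^{G'}_{c_i}$. Given $G$ and $o$, the $y^G_{c_i}$ are i.i.d.\ with law $\pi_G$. Pass to a further subsequence along which $\pi_G$ converges in distribution to a random law $\pi$. Since $(G',o)$ and $(G,o)$ have the same law, we obtain
\begin{equation}\label{iid}
\big(\pi_G,d_o,(y^G_{\bar a_i})_{i\le d_o}\big)\overset d\longrightarrow\big(\pi,D,(Y_i)_{i\le D}\big).
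\end{equation}
Here $D$ is independent of $\pi$, and the $Y_i$ are conditionally i.i.d.\ with law $\pi$. For continuous $\phi$ and $\chi$, \eqref{BP} gives
\[
\E\Big[\chi(\pi_G)\,d_o\int\phi\,d\pi_G\Big]=\E\Big[\chi(\pi_G)\sum_{k\le d_o}\phi\Big(\ell+\sum_{i\ne k}\gamma(y^G_{\bar a_i})\Big)\Big].
\]
In the limit, this says that $\pi$ almost surely solves \eqref{RDE}. By \eqref{kappa} and \eqref{kappa0}, $n^{-1}\E\max\cB_G$ is the mean of the expression inside \eqref{Phi}, evaluated at $y^G$. By \eqref{BP} and \eqref{iid}, it tends to $\E\Phi(\pi)$. So some solution has $\Phi(\pi)\ge\varphi$.

\para{General $D$ and $\ell$.} The truncation $\PP^\Delta$ of Section \ref{s-trunc} is ${\rm UGW}(D_\Delta)$, where $D_\Delta=\mathbf 1_{\{D\le\Delta\}}{\rm Bin}(D,\mathbb P(D^*<\Delta))$. Choose $\ell_\Delta\to\ell$ such that the previous step gives a solution $\pi_\Delta$ for $(D_\Delta,\ell_\Delta)$. The corresponding pressures tend to $\varphi$, by \eqref{trunc} and because the pressure is $1$-Lipschitz in $\ell$.

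Since $\gamma$ is bounded and $D_\Delta^*\to D^*$ in distribution, the laws $\pi_\Delta$ are tight. Any limit $\pi$ solves \eqref{RDE}. The Bethe functionals converge along the same subsequence, because $|\log\zv|\le C(1+d)$ and $D_\Delta\le D$. Hence $\Phi(\pi)\ge\varphi$.\qed

\section{The Bethe formula for random cluster models: Proof of Theorem \ref{t-betherc}}

\subsection{The case $q\ge2$}
We use the rank-2 approximation of \cite{BBC,CH}, and recall why it holds. Take the ferromagnetic two-spin model
\[
\psi(+,+)=1+w,\quad\psi(+,-)=1,\quad\psi(-,-)=1+\frac w{q-1},\quad\bar\psi(+)=1,\quad\bar\psi(-)=(q-1)\e^{-B}.
\]
Expand the product of the factors $1+(\psi-1)$ over the edges. With $e_A(C)$ the number of edges of $A$ in $C$, this gives
\[
Z_G(\psi,\bar\psi)=\sum_Aw^{|A|}\prod_{C\in\mathscr C(A)}\big(1+(q-1)^{|C|-e_A(C)}\e^{-B|C|}\big).
\]
A cluster that is a tree has the same weight as in \eqref{Z}. For any other cluster, both weights lie in $[1,q]$. The number of such clusters is at most $|G|/r$ plus the number of vertices whose $r$-ball is not a tree. So $\varphi_\PP(q,w,B)=\varphi_\PP(\psi,\bar\psi)$.

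Under the substitution $h=y+\log(q-1)$, we have $\nu_y=(P(h),(q-1)Q(h))$, and the two-spin quantities become those in \eqref{rcfun}. Part (a) now follows from Theorem \ref{t-bethe2}.\qed

\subsection{The case $0<q\le2$}
Assume that $B>0$ until the last step.

\para{Uniqueness.} On $[0,\infty]$, $g$ increases from $0$ to $\log(1+w)$, and
\[
\frac{w(w+q)}{g'(h)}=(1+w)\e^h+(q-1)(w+q-1)\e^{-h}+\text{const}.
\]
The right side is non-decreasing on $[0,\infty)$, because $(1+w)-(q-1)(w+q-1)=(2-q)(w+q)\ge0$. So $g$ is concave there.

On any locally finite graph, let $\underline h^r\le\overline h^r$ be the $r$th iterates of \eqref{BP}, started from $0$ and from $\infty$. Put $\alpha=1-g(B)/g(\infty)\in(0,1)$. We claim that $g(\underline h^r)\ge(1-\alpha^r)g(\overline h^r)$ on every directed edge. This is clear for $r=0$. If it holds for $r$, then $\underline h^{r+1}\ge\alpha^rB+(1-\alpha^r)\overline h^{r+1}$. By concavity,
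\[
g(\underline h^{r+1})\ge\alpha^rg(B)+(1-\alpha^r)g(\overline h^{r+1})\ge(1-\alpha^{r+1})g(\overline h^{r+1}).
\]
The claim follows, and it implies that
\begin{equation}\label{contr}
\overline h^{r+1}_{u\to v}-\underline h^{r+1}_{u\to v}\le d_u\alpha^r\log(1+w).
\end{equation}
Hence there is a unique non-negative solution $h$, and it is continuous in the local topology.

\para{The derivative of the Bethe functional.} For finite $G$, let $\mathcal A_G(w)=\sum_v\log\zv-\sum_e\log\ze$, evaluated at this solution. Then $|G_n|^{-1}\mathcal A_{G_n}(w)\to\Phi(h)$.

The Jacobian $\mathcal J$ of the recursion at $h$ has non-negative entries. Since $xg'(x)\le g(x)$, it satisfies $\mathcal Jh\le h-B$, so its spectral radius is less than $1$. By the implicit function theorem, $h$ is continuously differentiable in $w>0$. Directly from \eqref{rcfun},
\[
\zv(h_1,\dots,h_d)=\zv(h_2,\dots,h_d)\,\ze\Big(h_1,B+\sum_{j\ge2}g(h_j)\Big).
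\]
This identity remains true when the first edge carries its own parameter $w$, which then appears only in $\ze$ on the right. It shows that $\mathcal A_G$ is stationary in each message, and that
\begin{equation}\label{dA}
\mathcal A_G'(w)=\sum_{e}\frac{t_e}{1+wt_e},\qquad t_{uv}=P(h_{u\to v})P(h_{v\to u})+(q-1)Q(h_{u\to v})Q(h_{v\to u}).
\end{equation}

\para{Edge probabilities.} Consider first a finite rooted tree with fields $B_x\ge0$, so that a cluster $C$ has weight $1+(q-1)\exp(-\sum_{x\in C}B_x)$. Split the weight of the root cluster into its two terms, and write accordingly $Z=Z_1+(q-1)Z_0$. In terms of the subtrees $j$ of the root,
\[
Z_1=\prod_j(Z^j+wZ_1^j),\qquad Z_0=\e^{-B_{\rm root}}\prod_j(Z^j+wZ_0^j).
\]
So the messages $\log(Z_1/Z_0)$ satisfy \eqref{BP} with the fields $B_x$. Splitting the tree at an edge $e$ shows that $e$ is present with probability $wt_e/(1+wt_e)$.

Now let $e$ be an edge of $G_n$ whose $(r+R)$-ball is a tree, and let $\Lambda$ be its $r$-ball. Condition on the edges outside $\Lambda$. For $x\in\Lambda$, let $n_x$ be the size of the cluster of $x$ formed by these edges. Such a cluster can contain two vertices of $\Lambda$ only if it has more than $R$ vertices. Clusters of that size have weight $1+O(\e^{-BR})$. Hence, up to a constant and a factor $(1+O(\e^{-BR}))^{|\Lambda|}$, the conditional weights are those of the model on the tree $\Lambda$ with fields $B_x=Bn_x$.

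These fields equal $B$ at distance less than $r$ from $e$. So the two messages along $e$ lie between $\underline h^r$ and $\overline h^r$. Let $n\to\infty$, then $R\to\infty$, and then $r\to\infty$. With $\mu_n$ the random cluster measure on $G_n$, \eqref{contr} gives
\[
\frac1{|G_n|}\sum_e\Big|\mu_n(e\in A)-\frac{wt_e}{1+wt_e}\Big|\longrightarrow0.
\]

\para{Conclusion.} We have $\partial_w\log Z_{G_n}=\sum_e\mu_n(e\in A)/w$. These summands, and those in \eqref{dA}, are bounded uniformly in $w$. Moreover, $\log Z_{G_n}$ and $\mathcal A_{G_n}$ have the same limit as $w\downarrow0$. Integrating in $w$, dominated convergence gives $\varphi_\PP(q,w,B)=\Phi(h)$.

Finally, as $B\downarrow0$ the solutions decrease to a solution for $B=0$. It dominates every non-negative solution for $B=0$, since each iterate $\overline h^r$ does. The pressure is Lipschitz in $B\ge0$, and $\Phi$ converges by dominated convergence. This proves part (b).\qed

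\section{Failure of convergence: Proof of Proposition \ref{p-counter}}\label{s-counter}
Take $w\in(0,1)$ and $q=1+w^2$. After extracting the factor $\e^{-B|G|}$, the cluster weight is $\theta(m)=w^2+\e^{Bm}$. Put $\rho=(\theta(1)+w\e^B)/(\theta(1)+w)<1$, and choose an integer $t$ with $\rho^t\le w^2$.

Let $H$ be a $d$-regular graph with $N$ vertices and $M=dN/2$ edges. Form $H'$ by placing a midpoint on each edge, and form $G(H)$ by attaching $t$ leaves to each midpoint. Sum over the edges to the leaves. Up to a factor that depends on $H$ only through $N$, the partition function of $G(H)$ is
\[
Z'(H)=\sum_{A\subseteq E(H')}w^{|A|}\prod_{C\in\mathscr C(A)}\big(w^2+\e^{B|C|}\rho^{\,tj(C)}\big),
\]
where $j(C)$ is the number of midpoints in $C$. A cluster that contains a midpoint has weight in $[w^2,2w^2]$. Any other cluster is a single vertex of $H$, with weight in $[\e^B,2]$. Let $c(A)$ be the number of clusters that contain a midpoint, and let $\omega(H)=\min_A(|A|+2c(A))$. Then
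\begin{equation}\label{trop}
|\log Z'(H)-\omega(H)\log w|\le C(d,B)N,
\end{equation}
with a constant that does not depend on $w$.

\para{A lower bound on $\omega$.} Let $S$ be the set of vertices of $H$ that meet an edge of $A$. Then $|A|\ge M+|S|-c(A)$. An edge of $H$ with no end in $S$ gives an isolated midpoint, so there are at most $c(A)$ such edges. Therefore $H$ has an independent set of size at least $N-|S|-c(A)$. With $\alpha(H)$ the independence number, we obtain
\[
\omega(H)\ge M+N-\alpha(H).
\]

\para{An upper bound for bipartite graphs.} Let $H$ have sides $V_1$ and $V_2$. Select each vertex of $V_2$ with probability $(\log d)/d$, and add a neighbour of each vertex of $V_1$ that has no selected neighbour. This shows that some $R\subseteq V_2$ with $|R|\le N(1+\log d)/(2d)$ dominates $V_1$. Let $A$ be a maximal forest in the subgraph of $H'$ induced by $V_1\cup R$ and the midpoints. Each of its components meets $R$, so $c(A)\le|R|$. Hence
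\[
\omega(H)\le M+N/2+|R|+c(A)\le M+N/2+N(1+\log d)/d.
\]

\para{Conclusion.} Fix $d$ large. By \cite{Bol}, there are $d$-regular graphs $H_n$ with girth tending to infinity and $\alpha(H_n)\le0.1|H_n|$. For these graphs, $\omega/N\ge d/2+0.9$. Their bipartite double covers $\tilde H_n$ also have girth tending to infinity, and satisfy $\omega/N\le d/2+0.6$. By \eqref{trop}, for small $w$ the pressures of $G(H_n)$ and $G(\tilde H_n)$ stay a positive distance apart. Both sequences converge locally to the same tree, so alternating between them proves the proposition.\qed

\end{document}
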